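\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator\aut{Aut}
\DeclareMathOperator\End{End}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\PSL{PSL}
\DeclareMathOperator\rk{rk}
\DeclareMathOperator\supp{supp}
\newcommand\f{\varphi}
\newcommand\bG{\mathbf G}
\newcommand\bC{\mathbf C}
\newcommand\bp{\mathbf p}
\newcommand\Zn{\mathbb Z/n\mathbb Z}
\newcommand\gen[1]{\langle #1\rangle}
\newcommand\Part[2]{\par\smallskip\noindent{\bf Part~#1}\ {\em #2}}

\begin{document}

\title{Chernikov centralizers in locally finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
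We answer a question of Hartley:
a locally finite group in which some element has a Chernikov centralizer
contains a solvable subgroup of finite index.
Along the way we settle the remaining case $p=2$
of a problem of Thompson on $p$-length.
\end{abstract}

\maketitle

\section{Introduction}

Shunkov proves in \cite{Shn} that a periodic group with an involution
whose centralizer is finite is {\em almost solvable},
that is, it has a solvable subgroup of finite index.
Later work allows elements of other orders, and allows the centralizer to be
a {\em Chernikov group}:
a finite extension of a direct product of finitely many Pr\"ufer groups.
For an element $x$ of a locally finite group $G$
the following are known (see also the survey \cite{Shm}).
\begin{enumerate}
\item
If $C_G(x)$ is Chernikov and $x$ is an involution,
then $G$ is almost solvable \cite{As,H1}.
This extends to $2$-elements $x$ such that the involution of $\gen x$
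has nilpotent centralizer \cite{KMS}.
\item
If $C_G(x)$ is Chernikov and $x$ has prime power order,
then $G$ is almost locally solvable \cite{H2}.
\item
If $C_G(x)$ is finite and $x$ has prime order or order $4$,
then $G$ is almost solvable \cite{K1,MK2}.
\item
If $C_G(x)$ is finite, then $G$ is almost locally solvable \cite{H3}.
By a recent theorem of Khukhro \cite{K3},
a subgroup of finite index then has a finite normal series
with locally nilpotent factors.
\end{enumerate}

Hartley asked whether a locally finite group is almost solvable
whenever one of its elements has a Chernikov centralizer.
The question is recorded in \cite[Problem~13.6]{Kou};
see also \cite[Problem~13.8]{Kou}.

We prove that it is, with no restriction on the order of the element
(Theorem~\ref{main}).

The first obstacle is the one that Guralnick and Haran face in \cite{GH}:
a cyclic group of automorphisms whose order is not a prime power
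need not normalize any Sylow subgroup.
They treat one normal section at a time and examine the orbits of the
operators on its components.
Regular orbits yield free modules.
On any other orbit the problem passes to a stabilizer,
and its solution is carried back along coset representatives
\cite[Lemmas~4.2--4.4]{GH}.
Section~2 has a similar step, which we iterate until the stabilizer is trivial.
That produces many fixed points, and so bounds the Fitting height.
Section~3 deals with simple groups,
and the classification of finite simple groups enters the proof
of the main theorem only through its nonsolvable case.
The second obstacle is the derived length of $p$-groups.
In Section~4 we overcome it by induction on the number of eigenvalues
of the automorphism on a module.
There we rely on the theorems of Kreknin \cite{Kr}
and of Makarenko and Khukhro \cite{MK1} about Lie rings.

Section~2 also answers a question of Thompson
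(see the introduction of \cite{K2}).
Let a $p$-group $P$ act on a finite $p$-solvable group $G$,
with no nontrivial fixed points on any $P$-invariant $p'$-section.
Is the $p$-length of $G$ bounded in terms of $|P|$?
Rae \cite{Ra} and Hartley and Rae \cite{HR} prove this
for odd $p$ and for cyclic $P$.
Corollary~\ref{thompson} covers $p=2$.

\section{Regular Orbits and Fitting Height}

Groups in Sections~2--4 are finite, apart from algebraic groups,
and they act from the right.
A quantity is {\em $(a,b,\dots)$-bounded}
if it is at most some function of $a,b,\dots$ alone.
We write $F_k(G)$ for the terms of the Fitting series,
$h(G)$ for the Fitting height,
and $\gamma_\infty(G)$ for the nilpotent residual.
The {\em rank} $\rk G$ is the largest dimension
of an elementary abelian section of $G$.
The number of prime factors of $|B|$, with multiplicities, is $\ell(B)$.

In the first lemma we detect the Fitting height by a few conjugates,
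an idea found in \cite{Fl}.

\begin{lemma}\label{small commutator}
Let $H$ be a solvable group of automorphisms of an abelian group $W$.
If $b\in H$ and $|[W,b]|\le m$, then $h(\gen{b^H})$ is $m$-bounded.
\end{lemma}

\begin{proof}
For a group $K$ put $K_0=K$ and $K_{i+1}=\gamma_\infty(K_i)$.
Let $K$ be solvable and generated by a normal subset $Y$, with $K_i\ne1$.
We claim that some $i+1$ elements of $Y$
generate a subgroup $M$ with $M_i\ne1$.

This is clear for $i=0$.
For $i>0$ pass to a quotient in which $V=K_i$ is a minimal normal subgroup.
Then $K_{i-1}$ induces on $V$ a nontrivial nilpotent normal subgroup
of an irreducible group, so it acts coprimely.
By induction, applied to $K/C_K(V)$, some $i$ elements of $Y$
generate a subgroup $L$ with $V_1:=[V,L_{i-1}]\ne1$.
Let $1\ne w\in V_1$.
Since $C_{V_1}(L)=1$, one of these generators $y$ does not commute with $w$.
Put $M=\gen{L,y^w}$.
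Then $1\ne M\cap V_1=[M\cap V_1,L_{i-1}]$,
whence $M\cap V_1\le M_i$. This proves the claim.

So if $h=h(\gen{b^H})>0$, then $h$ conjugates of $b$
generate a group $M$ of Fitting height $h$, and $|[W,M]|\le m^h$.
The nontrivial $M$-composition factors of $W$ have dimension
at most $h\log_2m$, and their common centralizer in $M$ is nilpotent.
A solvable irreducible linear group of degree $d$
has derived length $O(\log 2d)$ \cite[\S3]{MW}.
Hence $h\le 1+O(\log(2h\log_2m))$, which bounds $h$.
\end{proof}

In the next two lemmas a group $A$ of order $n$ acts on a solvable group $G$,
and $s\ge1$.
We are given characteristic subgroups $G=G_0\ge G_1\ge\cdots$
such that for every $i$:
\begin{itemize}
\item[(a)]
$G_{i+1}\le\gamma_\infty(G_i)$,
and $G_{i+1}\le[G_i,b]$ for all $1\ne b\in A$;
\item[(b)]
$G_{i+1}$ acts trivially on every $G_i$-set of size at most $(2ns)^2$;
\item[(c)]
if $1\ne b\in A$ and $G_i\gen b$ acts on an abelian group $W$,
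with $G_{i+1}$ acting nontrivially, then $|[W,b]|\ge4n^2$.
\end{itemize}

\begin{lemma}\label{orbits}
Let $B\le A$ and let $G_iB$ act on a finite set $\Omega$.
If $G_{i+3\ell(B)+1}$ acts nontrivially,
then $B$ has more than $s$ regular orbits on $\Omega$.
\end{lemma}

\begin{proof}
We use induction on $|B|$; the case $B=1$ follows from (b).
Note that if $B$ preserves a partition of $\Omega$,
then distinct regular orbits of the stabilizer of a part on that part
lie in distinct regular orbits of $B$.
So we may assume that $G_i$ is transitive.

Let $\Omega_j$ be the set of orbits on $\Omega$
of the derived subgroup $G_i^{(j)}$.
Take the least $j$ such that $G_{i+1}$ acts nontrivially on $\Omega_j$.
Then $j\ge1$, and $G_{i+1}$ preserves each fiber of $\Omega_j\to\Omega_{j-1}$.

{\em Case I: $G_{i+3}$ acts trivially on $\Omega_j$.}
By (a), $B$ acts nontrivially on $\Omega_j$.
So some $\Delta\in\Omega_j$ has a stabilizer $B_1<B$.
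The group $G_{i+3}B_1$ acts on $\Delta$.
The normal subgroup $G_{i+3\ell(B)+1}$ of the transitive group $G_i$
acts nontrivially on $\Delta$.
Now apply induction to $B_1$, with $i+3$ in place of $i$.

{\em Case II: $G_{i+3}$ acts nontrivially on a fiber $\Phi$.}
Let $B_1$ be the stabilizer of $\Phi$ in $B$.
The group $W$ induced on $\Phi$ by $G_i^{(j-1)}$ is abelian and transitive.
So it is regular and self-centralizing in the symmetric group of $\Phi$.
Since $G_{i+2}$ induces a nonabelian group on $\Phi$,
it does not centralize $W$.
By (b), $|\Phi|>(2ns)^2$.
By (c), each $1\ne b\in B_1$ fixes at most
$|C_W(b)|\le|\Phi|/4n^2$ points of $\Phi$.
Thus more than $ns$ points of $\Phi$, and hence of $\Omega$,
have trivial stabilizer in $B$.
\end{proof}

\begin{lemma}\label{modules}
Put $t=3\ell(A)+1$.
Let $U$ be an irreducible $GA$-module over an algebraically closed field
of characteristic $q>0$, on which $G_{t+2}$ acts nontrivially.
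Then $U$ has more than $s$ trivial $A$-composition factors.
\end{lemma}

\begin{proof}
Let $N$ be the image of $G_t$ in $\GL(U)$.
Then $F=F(N)$ is a $q'$-group.
If $N$ has a noncentral characteristic abelian subgroup,
then $G_t$ permutes its eigenspaces nontrivially.
By Lemma~\ref{orbits}, $A$ has more than $s$ regular orbits on them,
and each gives a fixed vector.

So assume that every characteristic abelian subgroup of $N$ is central.
Then $F$ has class at most $2$ and $Z=Z(F)$ is central in $N$.
The derived subgroup of $C_N(F/Z)$ lies in $C_N(F)=Z$,
so $C_N(F/Z)$ is nilpotent.
By (a), $G_{t+1}$ therefore acts nontrivially on $F/Z$.

For an eigencharacter $\lambda$ of $Z$ put
$R_\lambda=\{x\in F\mid \lambda([x,F])=1\}$.
These subgroups are normal in $N$ and intersect in $Z$.
Split each $\lambda$-eigenspace into eigenspaces of $R_\lambda$.
This decomposes $U$ into $F$-submodules which $A$ permutes.
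Fix $\lambda$ such that $G_{t+1}$ acts nontrivially on $W=F/R_\lambda$.
Let $U'$ be a summand belonging to $\lambda$,
let $B$ be its stabilizer in $A$, and let $d=\dim U'$.
Let $\chi$ be the Brauer character of $F\rtimes B$ on $U'$.

If $b\in B$ is $q$-regular,
then $\chi$ is afforded on $F\gen b$ by a complex unitary representation.
It vanishes on $F\smallsetminus R_\lambda$.
So elements of $F$ in distinct cosets of $R_\lambda$ are orthogonal
for the trace inner product.
Hence $d^2\ge|W|>(2ns)^2$, by (b).
If $b\ne1$, then by (c) at least $4n^2$ of the conjugates $b^x=b[b,x]$,
with $x\in F$, are pairwise orthogonal.
Bessel's inequality for the identity matrix gives $4n^2|\chi(b)|^2/d\le d$,
that is, $|\chi(b)|\le d/2n$.

Let $\theta$ be the character of the projective cover
of the trivial $B$-module.
The number of trivial $B$-composition factors of $U'$ is
$$
\frac1{|B|}\sum_{b\ q\text{-regular}}\chi(b)\overline{\theta(b)}
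\ \ge\ \frac{\theta(1)d}{2|B|}\ >\ s .
$$
The $A$-module induced from $U'$ has at least as many, and it embeds in $U$.
\end{proof}

We come to the main result of this section.
It is related to theorems of Dade \cite{Da},
of Hartley and Isaacs \cite{HI}, and of Khukhro and Mazurov \cite{KMa}.
Here, however, $A$ is arbitrary and the action need not be coprime.

\begin{theorem}\label{fitting}
There are functions $k(n)$ and $f(n,r)$ with the following property.
Let a group $A$ of order at most $n$ act on a solvable group $G$,
and let $p$ be a prime.
Suppose that every $A$-invariant elementary abelian $p'$-section of $G$
centralized by $A$ has rank at most $r$.
Then $|G:F_{k(n)}(G)|\le f(n,r)$.
\end{theorem}

\begin{proof}
We use induction on $n=|A|$.
The hypothesis passes to $A$-invariant sections.
Call a group {\em low} if it has a normal subgroup
of $(n,r)$-bounded index and $n$-bounded Fitting height.
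Sections of low groups are low.
So is an extension of a low group by a low group:
pass to the centralizer of the middle factor of bounded order.
We use such operations only an $n$-bounded number of times.

\Part{A}{If $N\le G$ is $A$-invariant and $1\ne B\le A$,
then $N/[N,B]$ is low.}
We may assume this for all subgroups of $A$ that properly contain $B$.
Put $R=[N,B]$ and $A_1=N_A(B)$,
and let $1=a_1,\dots,a_e$ represent the right cosets of $A_1$ in $A$.
After factoring out $\bigcap_iR^{a_i}$ we may assume that it is trivial.
Put
$$
T=\bigcap_{i>1}R^{a_i},\qquad M=\bigcap_{i>1}RR^{a_i},
$$
with $T=M=N$ if $e=1$.
Since $RR^{a_i}=[N,\gen{B,B^{a_i}}]$, the group $N/M$ is low.
For $e>1$ we have $\gamma_{e-1}(M)\le R[R^{a_2},\dots,R^{a_e}]\le RT$.
So $N/RT$ is low.

As $T\cap R=1$, we have $RT/R\cong T$, and $A_1/B$ acts on $T$.
Moreover, the product of the $T^{a_i}$ is direct.
If a section $X$ of $T$ is centralized by $A_1$,
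then $\{\prod_ix^{a_i}\mid x\in X\}$ is a copy of $X$ centralized by $A$.
Thus $T$ and $A_1/B$ satisfy the hypothesis of the theorem.
By induction $T$ is low, and hence so is $N/R$.

\Part{B}{Construction of the $G_i$.}
Given $G_i$, let $G_i^*$ be the intersection of its normal subgroups
of index at most $m$.
Obtain $G_{i+1}$ from $G_i^*$ by applying $\gamma_\infty$ exactly $c$ times.
By Part~A and Lemma~\ref{small commutator},
if $b\ne1$ and $|[W,b]|<4n^2$, then $G_i$ induces a low group on $W$.
So for suitable $c=c(n)$ and $m=m(n,r)$
conditions (a)--(c) hold with $s=nr+1$.

An $A$-module over a field has Loewy length at most $n$.
Hence an $A$-invariant elementary abelian $p'$-section of $G$
has at most $nr$ trivial composition factors,
also after extension of scalars.
By Lemma~\ref{modules},
$G_{t+2}$ centralizes every $p'$-chief factor of $GA$ inside $G$.
So it has a normal $q$-complement for every $q\ne p$,
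and $h(G_{t+2})\le2$.

Each $G_i/G_i^*$ has derived length at most $m$.
In particular, if $r=0$, then $h(G)\le h_0$ for some $h_0=h_0(n)$.
For general $r$ it remains to prove the following.

\Part{C}{The group $Q=G_i/G_i^*$ is low.}
For an $A$-invariant section $X$ of $Q$ let $\kappa(X)$ count the trivial
factors of order prime to $p$ in an $A$-composition series
(compare \cite{GE}).
This count is additive in extensions
and does not increase on passing to subgroups.
The derived length and exponent of $Q$ are $(n,r)$-bounded,
and hence so is $\kappa(Q)$.

The $A$-invariant normal subgroups $R$ of index at most $m^n$ in $Q$
intersect trivially.
So if $K\trianglelefteq Q$ is $A$-invariant and $\kappa(K)>0$,
then $\kappa(K/(K\cap R))>0$ for one such $R$,
and thus $\kappa(K\cap R)<\kappa(K)$.
Starting from $Q$, we reach a subgroup $K$ of $(n,r)$-bounded index
with $\kappa(K)=0$.
By the case $r=0$ we have $h(K)\le h_0$.
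\end{proof}

Since $2$-solvable groups are solvable,
the case $r=0$ answers Thompson's question for $p=2$.

\begin{corollary}\label{thompson}
Let a $p$-group $P$ act on a solvable group $G$,
with no nontrivial fixed points on any $P$-invariant $p'$-section.
Then the Fitting height of $G$, and hence its $p$-length, is $|P|$-bounded.
\end{corollary}

To use a hypothesis on $C_G(\f)$ alone, we have to control quotients.

\begin{lemma}\label{quotients}
Let $\f\in\aut(G)$ satisfy $\f^n=1$ and $\rk C_G(\f)\le r$.
\begin{itemize}
\item[(a)]
If $\f$ has $p$-power order,
then the Sylow $p$-subgroups of $G$ have $(n,r)$-bounded rank.
\item[(b)]
Let $N\trianglelefteq G$ be solvable and $\f$-invariant, with $h(N)\le h$.
Then $\rk C_{G/N}(\f)$ is $(n,r,h)$-bounded.
Every prime divisor of $|C_{G/N}(\f)|$
divides $|C_G(\f)|$ or is $(n,r,h)$-bounded.
\end{itemize}
\end{lemma}

\begin{proof}
(a) This is well known.
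Let $S$ be a $\f$-invariant Sylow $p$-subgroup,
and let $E$ be a maximal abelian normal subgroup of $S\gen\f$.
The Jordan form of $\f$ on $\Omega_1(E\cap S)$ shows that
$d=\rk E\le nr+1$.
Now $S\gen\f/E$ is a $p$-group of automorphisms of $E$,
so its rank is at most $d(5d-1)/2$ \cite[Lemma~5]{Ro}.

(b) There is a characteristic series of $N$ of $(n,h)$-bounded length
in which each factor has order prime to $n$ or is a $p$-group with $p\mid n$.
So we may assume that $N$ is of one of these two kinds.
In the first case $C_G(\f)$ covers $C_{G/N}(\f)$.
In the second case the same holds for the $p'$-part of $\f$.
Replacing $G$ by the centralizer of that part,
we may assume that $\f$ has $p$-power order.

By (a), all $p$-sections of $G$ have rank at most some $(n,r)$-bounded $d$.
Let $q\ne p$, and let $Q$ be a $q$-subgroup of $G$
that maps onto a Sylow $q$-subgroup of $C_{G/N}(\f)$.
Then $C_Q(N)=O_q(QN)$ is $\f$-invariant and meets $N$ trivially,
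so it lies in $C_G(\f)$.
Finally, $Q/C_Q(N)$ embeds in $\GL(d,p)$, and $p\le n$.
\end{proof}

\begin{corollary}\label{height}
Let $G$ be solvable, and let $\f\in\aut(G)$ satisfy $\f^n=1$
and $\rk C_G(\f)\le r$.
Then $h(G)$ is $(n,r)$-bounded.
\end{corollary}

\begin{proof}
Let $k=k(n)$.
By Lemma~\ref{quotients}(b), Theorem~\ref{fitting} applies to $F_{k+1}(G)$
with an $(n,r)$-bounded number in place of $r$.
So $F_{k+1}(G)/F_k(G)$ has $(n,r)$-bounded order.
It contains its centralizer in $G/F_k(G)$,
so the order of $G/F_k(G)$ is $(n,r)$-bounded too.
\end{proof}

\section{Automorphisms of Simple Groups}

We begin by quoting \cite[Lemma~3.2]{GH}.

\begin{lemma}\label{nontrivial}
Every automorphism of a nonabelian simple group fixes a nonidentity element.
\end{lemma}

The next result is in the spirit of \cite{H2,H3}.
For groups of Lie type we refer to \cite{GLS,MT,St}.

\begin{prop}\label{simple}
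Let $S$ be a nonabelian simple group,
and let $\alpha\in\aut(S)$ satisfy $\alpha^n=1$ and $\rk C_S(\alpha)\le r$.
\begin{itemize}
\item[(a)]
Either $|S|$ is $(n,r)$-bounded,
or $S$ is of Lie type and its Lie rank is $(n,r)$-bounded.
\item[(b)]
If $S$ is of Lie type in characteristic $p$
and $C_S(\alpha)$ is a $\pi$-group for a finite set $\pi$,
then $|S|$ is $(n,r,p,\pi)$-bounded.
\end{itemize}
\end{prop}

\begin{proof}
If $S=A_m$ with $m>6$, then $\alpha$ is a permutation
with $j\ge m/n^2$ cycles of the same length.
So $C_S(\alpha)$ involves $A_j$, and $m$ is $(n,r)$-bounded.
Thus we may assume that $S=O^{p'}(\bG^F)$,
where $\bG$ is a simple adjoint algebraic group of rank $l$
and $F$ is a Steinberg endomorphism.
Let $q=q(F)$ be the absolute value of the eigenvalues of $F$
on the character lattice of an $F$-stable maximal torus.

The automorphism $\alpha$ extends to a bijective endomorphism of $\bG$
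that commutes with $F$, uniquely up to powers of $F$
\cite[\S\S1.15,~2.5]{GLS}.
With $F$ it generates an abelian group $\Gamma$ of abstract automorphisms,
and $\Gamma/\gen F\cong\gen\alpha$.
So $\Gamma=\gen\tau\times\gen{F_0}$,
where $\tau$ is an algebraic automorphism of order dividing $|\alpha|$
and $F_0$ is a Steinberg endomorphism with
$$
q(F_0)\ge q_0:=\max(p^{1/2},q^{1/n}).
$$
The fixed group of $\alpha$ in $\bG^F$ is $C_{\bG}(\tau)^{F_0}$.

Let $\tau'\in\gen\tau$ and $F_0'$ belong in the same way
to the $p'$-part $\alpha'$ of $\alpha$.
Then $\tau'$ is semisimple.
So it normalizes a Borel subgroup and a maximal torus in it,
and $\bC'=C_{\bG}(\tau')^\circ$ is reductive \cite[\S\S7,~8]{St}.
Let $u$ be the number of positive roots of $\bC'$.
A Sylow $p$-subgroup $P$ of $C_S(\alpha')$ has order at least $q(F_0')^u$.
By Lemma~\ref{quotients}(a), $\rk P$ is $(n,r)$-bounded.
The adjoint representation shows that $P$ has exponent $p^e$
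with $e=O(\log(l+1))$.
A $p$-group of bounded rank and exponent $p^e$ has order $p^{O(e)}$
\cite[2.8 and 2.13]{DDMS}.
Therefore
\begin{equation}\label{sylow bound}
q_0^{\,u}\le p^{\,c\log(l+1)},\qquad\text{where } c=c(n,r).
\end{equation}

(a) Let $l>8$ and $m=\lfloor l/2\rfloor-1$.
The first $m$ simple roots $\beta_1,\dots,\beta_m$ span a system of type $A_m$.
Either $\tau'$ fixes each of them,
or $\bG$ has type $A_l$ and $\tau'$ maps this system to an orthogonal one.
Put $\sigma=\tau'$ or $\sigma=\tau'^2$, respectively.
Then $\sigma$ acts on the root group of $\beta_i+\dots+\beta_j$
by a scalar $c_i\cdots c_j$, where each $c_i$ is an $n$th root of unity.
Any $n$ consecutive $c_i$ contain a run with product $1$.
So $\sigma$ centralizes a connected unipotent subgroup of this subsystem group
of dimension at least $\lfloor m/n\rfloor$.
In the second case $x\mapsto xx^{\tau'}$ embeds it in $\bC'$.
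In both cases $u\ge\lfloor m/n\rfloor$,
and \eqref{sylow bound} bounds $l$.

(b) By (a) it suffices to bound $q$.
If $u>0$, this follows from \eqref{sylow bound}.
Otherwise $\bC=C_{\bG}(\tau)^\circ\le\bC'$ is a torus.
It is nontrivial, because an algebraic automorphism of $\bG$
has infinitely many fixed points \cite[Theorem~21.5]{MT}.
We may assume that $q_0\ge2$, so $|\bC^{F_0}|\ge q^{1/n}-1$.
Add to $\pi$ all primes up to $l+1$.
These include the prime divisors of $|\bG^F:S|$,
so $\bC^{F_0}$ is now a $\pi$-group.
Its order divides $\prod_{i\le\dim\bG}(p^{if}-1)$, where $p^f=q^6$.
The $\pi$-part of $p^j-1$ is at most $c_1j$, with $c_1=c_1(p,\pi)$.
So $p^{f/6n}-1$ is at most a fixed polynomial in $f$, which bounds $f$.
\end{proof}

\section{Coprime Automorphisms of $p$-Groups}

Put $\bp=p$ for odd $p$ and $\bp=4$ for $p=2$.
A $p$-group is {\em $p$-central}
if all its elements of order dividing $\bp$ are central.
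This class is closed under subgroups and direct products.

We use a theorem of Alperin \cite[III.12.1]{Hu}.
Let $E$ be maximal among the abelian normal subgroups
of exponent dividing $\bp$ in a $p$-group $G$.
Then $E$ contains every element of $C_G(E)$ of order dividing $\bp$.
In particular, $C_G(E)$ is $p$-central.
The following consequence is known; compare \cite[III.12.2]{Hu}.

\begin{lemma}\label{p-central}
In a $p$-central $p$-group $G$, elements of order $p^e$ lie in $Z_e(G)$.
\end{lemma}

\begin{proof}
Put $Z=\Omega_1(G)$.
It suffices to show that $G/Z$ is $p$-central.
Choose $E/Z\le G/Z$ as in Alperin's theorem, and let $a\in E$ and $g\in G$.
Since $E'\le Z$, the $\bp$th power map is a homomorphism $E\to Z$.
So $[a,g]^{\bp}=1$, and $[a,g]$ is central.
Also $a^p$ is central, whence $[a,g]^p=[a^p,g]=1$.
Thus $E/Z$ is central in $G/Z$, and Alperin's theorem applies.
\end{proof}

For the rest of this section $G$ is a $p$-group
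and $\f$ is an automorphism of $G$,
with $\f^n=1$, $p\nmid n$, and $\rk C_G(\f)\le r$.
By coprimeness these conditions pass to $\f$-invariant sections.
We regard $\gen\f$ as an abstract cyclic group of order $n$.
Let $\omega$ be a primitive $n$th root of unity.
We treat two settings at once.
\begin{itemize}
\item[(I)]
Here $r=0$, $\Lambda=\mathbb Z_p[\omega]$, and $D(G)=G'$.
\item[(II)]
Here $r$ is arbitrary, $\Lambda=\mathbb F_p(\omega)$,
and $D(G)$ is the smallest normal subgroup with $p$-central quotient.
\end{itemize}
In both settings $D(G)\le G'$,
and every homomorphism $G\to H$ maps $D(G)$ into $D(H)$.
Our aim is to show that $D^k(G)=1$ for an $(n,r)$-bounded $k$.

A {\em module} is a finite $\Lambda[G\rtimes\gen\f]$-module $V$.
It is graded: $V=\bigoplus_{j\in\Zn}V_j$,
where $\f$ acts on $V_j$ as $\omega^j$.
Put $\supp V=\{j\mid V_j\ne0\}$.
{\em Length} means composition length over $\Lambda$.
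For $N\le G$ let $I_N$ be the augmentation ideal of $\Lambda N$.
By induction on $t<n$ we prove the following statement,
for all $G$ and $\f$ as above.
\begin{itemize}
\item[$(*_t)$]
For some $(n,r)$-bounded $k$,
the group $D^k(G)$ acts trivially on every module $V$ with $|\supp V|\le t$.
\end{itemize}
Clearly $(*_0)$ holds.
In Lemmas~\ref{few degrees}--\ref{gain}
we fix $1\le t\le n$ and assume $(*_{t-1})$.

\begin{lemma}\label{few degrees}
{\rm(a)}
If at most $t-1$ components of a module $V$ have length greater than $s$,
then $D^k(G)$ acts trivially on $V$ for some $(n,r,s)$-bounded $k$.

{\rm(b)}
If $\f^e$ centralizes $G$, where $e\mid n$ and $e\le t$,
then $D^k(G)=1$ for some $(n,r)$-bounded $k$.
\end{lemma}

\begin{proof}
(a) Composition factors of $V$ have length one and are centralized by $G$.
At most $ns$ of them lie outside the given $t-1$ degrees.
So $V$ has a series with at most $2ns+1$ factors,
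each centralized by $G$ or supported in those degrees.
Apply $(*_{t-1})$, and recall that the stability group of such a series
has derived length at most $2ns$.

(b) In setting (I), let $C$ be a characteristic subgroup of class at most $2$
with $C_G(C)=Z(C)$ \cite[III.13.6]{Hu}.
The modules $Z(C)\otimes\Lambda$ and $(C/Z(C))\otimes\Lambda$
have at most $e-1$ nonzero components.
So $D^k(G)$ centralizes them for a suitable $k$, and then $D^{k+2}(G)=1$.

In setting (II), take $E$ as in Alperin's theorem,
and let $E^*$ be the product of its $\gen\f$-conjugates.
The Frattini series of $E^*$ has at most $2n$ factors.
After tensoring with $\Lambda$, each satisfies (a) with $s=r$.
So $D^k(G)\le C_G(E)$ for a suitable $k$, and then $D^{k+1}(G)=1$.
\end{proof}

\begin{definition}
A {\em triple} $(G,L,U)$ consists of $G$,
a module $U$ with $|\supp U|\le t$,
and a Lie subalgebra $L$ of $\End_\Lambda(U)$, such that
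$L$ is normalized by $G\gen\f$,
the associative algebra generated by $L$ is nilpotent,
and the component $L_0$ has length at most $s$.
An ideal of $L$ is {\em invariant} if $G\gen\f$ normalizes it.
For $X\subseteq L$ and $H\le G$,
let $[X,H]$ be the span of the elements $x^h-x$.
Products and powers of subspaces of $L$ are taken in $\End_\Lambda(U)$.
\end{definition}

In the next three lemmas it is essential
that the exponents do not depend on $s$.

\begin{lemma}\label{abelian}
Let $(G,L,U)$ be a triple and $A$ an abelian invariant ideal of $L$.
There are an invariant ideal $A^*\subseteq A$ and an $(n,r,s)$-bounded $k$
such that $[A,D^k(G)]\subseteq A^*$ and $(A^*)^t=0$.
\end{lemma}

\begin{proof}
Put $T=\supp U$.
For $l\in T$ let $A(l)$ be the invariant ideal
generated by the $A_j$ with $l+j\notin T$.
The support of $A/A(l)$ lies in $T-l$,
which has at most $t-1$ nonzero elements.
Put $A^*=\bigcap_lA(l)$.
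By Lemma~\ref{few degrees}(a),
$[A,D^k(G)]\subseteq A^*$ for a suitable $k$.
It suffices to show that the commutative product $\Pi=\prod_lA(l)$ is zero.

Put $U^0=U$ and $U^{i+1}=U^iI_G+U^iL$.
These are graded, invariant under $G$ and $L$, and zero for large $i$.
Fix $i$ and $l$, and put
$$
Y=U^{i+1}A(l),\qquad X=\{x\in A(l)\mid U^i_l\,x\subseteq Y\}.
$$
Then $Y$ is invariant under $G$ and $L$.
For $u\in U^i_l$, $x\in X$, $g\in G$, and $y\in L$ we have
$$
ux^g=\bigl(ux+u(g^{-1}-1)x\bigr)g\in Y,\qquad u[x,y]=uxy-uyx\in Y .
$$
So $X$ is an invariant ideal.
It contains the generators of $A(l)$, since they annihilate $U_l$.
Hence $X=A(l)$.
Writing the factor $A(l)$ first, we get $U^i_l\,\Pi\subseteq U^{i+1}\Pi$.
This holds for all $l$ and $i$, so $U\Pi=0$.
\end{proof}

\begin{lemma}\label{class two}
Let $(G,L,U)$ be a triple.
Let $B$ be an invariant ideal such that $[B,B]$
is central in $L$ and centralized by $G$.
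There are an invariant ideal $B^*\subseteq B$,
an $(n,r,s)$-bounded $k$, and an $n$-bounded $c$
such that $[B,D^k(G)]\subseteq B^*$ and $[B^*,B]^c=0$.
\end{lemma}

\begin{proof}
\Part{A}{Definition of $B^*$.}
For each $j$ choose a $\Lambda$-submodule $X_j\subseteq B_j$
of colength at most $s^2$, with $X_0=0$, such that
\begin{equation}\label{stable}
[X,B_{-j}]=[X_j,B_{-j}]
\quad\text{for all $X\subseteq X_j$ of colength at most $s$.}
\end{equation}
To find it, start from $B_j$ and pass to $X$ whenever \eqref{stable} fails.
This happens at most $s$ times, because $[B_j,B_{-j}]\subseteq L_0$.

Put $Z(j)=[X_j,B]$ and $B(j)=\{x\in B\mid[x,B]\subseteq Z(j)\}$.
By the hypothesis on $[B,B]$,
the set $B(j)$ is an invariant ideal, and it contains $X_j$.
Let $\Sigma$ range over the subsets of $\Zn$ of size $t-1$, and put
$$
B^*=\bigcap_\Sigma\ \sum_{j\notin\Sigma}B(j).
$$
By Lemma~\ref{few degrees}(a),
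$[B,D^k(G)]\subseteq B^*$ for a suitable $k$.

We have $[B^*,B]\subseteq\sum_{j\notin\Sigma}Z(j)$ for every $\Sigma$.
Expanding one factor at a time, we see that $[B^*,B]^t$ lies in the sum
of the products $\Theta=\prod_{j\in S}Z(j)$ with $|S|=t$.
These products commute.
So it suffices to bound the nilpotency index of one such $\Theta$
in terms of $n$.
We may assume that $0\notin S$.

\Part{B}{Reduction to a count of degrees.}
From now on let $U$ be any graded $B$-module
whose support $T$ has at most $t$ elements.
Consider the $2n^2$ homogeneous central subspaces
$[B_i,B_{i'}]$ and $[X_i,B_{i'}]$.
Call those that act nontrivially on $U$ {\em active},
and let $\Omega$ be their product.
We bound the index of $\Theta$ on $U$
by induction on $|T|$ plus the number of active subspaces.
Let $c'$ be a bound for all smaller values.
We may assume that every $Z(j)$ with $j\in S$ acts nontrivially.

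In Part~C we show that $U_l\Omega^t=0$ for some $l\in T$.
Granting this, the submodule $U\Omega^t$
has fewer nonzero components than $U$, so $\Theta^{c'}$ annihilates it.
For each active $Z$, induction applied to $U/UZ$
gives $U\Theta^{c'}\subseteq UZ$.
Hence $U\Theta^{2n^2tc'}\subseteq U\Omega^t$, which completes the induction.

\Part{C}{The count.}
Suppose that $U_l\Omega^t\ne0$ for every $l\in T$.
Then the degree of each active subspace lies in the subgroup
$P=\{j\mid T+j=T\}$.
So $B_i$ and $B_{i'}$ commute on $U$ unless $i+i'\in P$.

We make a list $a_1,\dots,a_\nu$ of nonzero cosets of $P$.
For each pair $\{a,-a\}$ of nonzero cosets whose union meets $S$,
we list one member $a$ that meets $S$.
We list it twice in a row if $a\ne-a$
and $j,-j\in S$ for some $j\in a$.
Then $\nu\le t$.
Since $0\notin S$,
\begin{equation}\label{count}
t=|S|<(\nu+1)|P| .
\end{equation}

Fix $l\in T$ and $u\in U_l$ with $u\Omega^t\ne0$.
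We successively choose homogeneous $x_i,y_i\in B$,
with degrees in $a_i$ and $-a_i$, so that $z_i=[x_i,y_i]$ satisfy
$uz_1\cdots z_i\Omega^{t-i}\ne0$.
At each step a suitable $z_i$ exists
in any spanning set of any active subspace.
If $a_i$ is listed once, take $j\in S\cap a_i$
and use an active subspace $[X_j,B_{i'}]$.

Now let $a_i=a_{i+1}\ni j$, with $j,-j\in S$.
First use an active subspace $[X_{-j},B_{i'}]$, so that $y_i\in X_{-j}$.
We want $x_{i+1}\in X_j$ to commute with $y_i$ on $U$.
If $[X_j,B_{-j}]$ is not active, this is automatic,
and we use any active $[X_j,B_{i'}]$.
If it is active, then by \eqref{stable} it equals $[X,B_{-j}]$,
where $X$ is the centralizer of $y_i$ in $X_j$.
So we can take $x_{i+1}\in X$.

On $U$ the $x_i$ commute with each other, and $[x_h,y_i]=0$ for $h>i$.
Therefore, as operators on $U$,
$$
[x_1\cdots x_\nu,\,y_1,\dots,y_\nu]=z_1\cdots z_\nu .
$$
Apply this to $u$ and expand the left side.
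We find a vector $v$, obtained by applying some distinct $y_i$ to $u$,
such that $vx_1\cdots x_\nu\ne0$.
No subproduct of the $x_i$ annihilates $v$.
So the degree of $v$ lies in
$$
T_0=\Bigl\{l'\ \Bigm|\ l'+P+\sum_{i\in J}a_i\subseteq T
\text{ for all }J\subseteq\{1,\dots,\nu\}\Bigr\}.
$$
Put $T_i=T_{i-1}\cup(T_{i-1}+a_i)$.
We have shown that $l\in T_\nu$, and $l\in T$ was arbitrary.
So $T=T_\nu$.
Each $T_i$ is a nonempty union of cosets of $P$.
If $T_i=T_{i-1}$, then $T_i+a_i=T_i$, and hence $T+a_i=T$,
which is impossible as $a_i\ne P$.
Thus $|T|\ge(\nu+1)|P|$.
By \eqref{count} this contradicts $|T|\le t$.
\end{proof}

\begin{lemma}\label{solvable}
Let $(G,L,U)$ be a triple in which the derived subalgebra $L^{(d)}$
is central in $L$ and centralized by $G$.
Then $[L,D^k(G)]^m=0$,
where $m=m(n,d)$ and $k$ is $(n,r,s,d)$-bounded.
\end{lemma}

\begin{proof}
The case $d=0$ is trivial, so let $d>0$ and $B=L^{(d-1)}$.
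If $U$ has a series of $n$-bounded length invariant under $G\gen\f$ and $L$,
it suffices to treat each factor, with $L$ replaced by its image.
So by Lemma~\ref{class two} we may assume that $[B^*,B]=0$.
Then $B^*$ is abelian.
By Lemma~\ref{abelian} we may further assume that
$D^k(G)$ centralizes $B^*$ as well as $B/B^*$.

Now $H=D^{k+1}(G)$ centralizes $B$.
So $[x^h,b]=[x,b]^h=[x,b]$ for $x\in L$, $h\in H$, and $b\in B$.
Hence the subalgebra $M$ generated by $[L,H]$ centralizes $B$.
As $M^{(d-1)}\subseteq B$, induction applies to $(H,M,U)$.
It gives $[M,K]^{m(n,d-1)}=0$, where $K=D^{k'}(H)$ for a suitable $k'$.
Finally, $[L,D(K)]\subseteq[[L,K],K]\subseteq[M,K]$.
\end{proof}

We need two theorems on a Lie $\Lambda$-algebra $L$
with an automorphism $\f$ of order dividing $n$.
There is $d=d(n)$ with the following properties.
In setting (I), if $L_0=0$, then $L^{(d)}=0$ \cite{Kr}.
In setting (II), if $\dim L_0\le s$, then $L$ has an ideal $K$
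of $(n,s)$-bounded codimension with $K^{(d)}=0$ \cite{MK1}.
By \cite{KM}, such a $K$ can be chosen
invariant under all automorphisms of $L$.
From now on $m=m(n,d(n))$; this number depends only on $n$.

\begin{lemma}\label{gain}
There is an $(n,r)$-bounded $k$ such that $H=D^k(G)$ satisfies
$$
VI_{[N,H]}^{\,m}\subseteq VI_N^{\,m+1}
$$
for every $\f$-invariant $N\trianglelefteq G$
and every module $V$ with $|\supp V|\le t$.
\end{lemma}

\begin{proof}
Put $U=\bigoplus_{i=0}^mVI_N^i/VI_N^{i+1}$.
The Lie algebra $\bigoplus_{i=1}^m(\gamma_i(N)/\gamma_{i+1}(N))\otimes\Lambda$
acts on $U$, with the class of $x$ acting as $x-1$.
Let $L$ be its image.
Then $(G,L,U)$ is a triple with $s=rm$.
Take $K=L$ in setting (I), and $K$ as above in setting (II).
By Lemma~\ref{few degrees}(a) and Lemma~\ref{solvable},
there is an $(n,r)$-bounded $j$ such that
$[L,D^j(G)]\subseteq K$ and $[K,D^j(G)]^m=0$.
So $[L,H]^m=0$ for $H=D^{j+1}(G)$.
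Apply this to $m$ elements of $[N,H]$ acting on $V/VI_N$.
\end{proof}

We can now prove the main step.

\begin{theorem}\label{p-groups}
Let $G$ be a finite $p$-group and let $\f\in\aut(G)$ satisfy $\f^n=1$,
where $p\nmid n$.
\begin{itemize}
\item[(I)]
If $C_G(\f)=1$, then $G$ has $n$-bounded derived length.
\item[(II)]
If $\rk C_G(\f)\le r$, then $G$ has a characteristic series
of $(n,r)$-bounded length with $p$-central factors,
namely the series of the $D^i(G)$.
\end{itemize}
\end{theorem}

\begin{proof}
By Lemma~\ref{few degrees}(b) with $e=t=n$,
it suffices to prove $(*_{n-1})$.
So let $1\le t<n$ and assume $(*_{t-1})$.
Fix $T\subseteq\Zn$ of size $t$.
In this proof $V$ ranges over all modules with support in $T$,
so that each inclusion we obtain also applies to submodules.
Put $P=\{j\mid T+j=T\}$ and $\psi=\f^{|P|}$.
Then $|P|\le t$, and $\psi$ fixes exactly the components with degrees in $P$.

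Take $H$ from Lemma~\ref{gain} and $k$ from $(*_{t-1})$.
Put $a=m+1$, so that $(m+1)^a>2m^a$, and define
$$
H_1=D^a(H),\qquad K=D^k(H_1),\qquad R=\gen{[K,\psi]^G}\le K .
$$
Put $R_0=R$ and $R_{i+1}=[R_i,H]$.
Since $H_1\le\gamma_a(H)$, we have $[R,H_1]\le R_a$.

\Part{A}{$VI_R^2\subseteq VI_{R_a}$.}
Factor out $VI_{R_a}$.
Then $R$ and $H_1$ commute on $V$.
Let $j\notin P$, and choose $l\in T$ with $l+j\notin T$.
The $H_1\gen\f$-module $V/V_l\Lambda H_1$ has support in $T\smallsetminus\{l\}$.
By $(*_{t-1})$ for $H_1$ we get $VI_K\subseteq V_l\Lambda H_1$.
An element of degree $j$ in $\Lambda R$ annihilates $V_l$
and commutes with $H_1$ on $V$.
So it annihilates $VI_K$.

Hence $g$ and $g^\psi$ act alike on $VI_K$ for every $g\in R$.
By coprimeness $[K,\psi]=[K,\psi,\psi]\le[R,\psi]$,
so $[K,\psi]$ acts trivially on $VI_K$.
As $VI_K$ is $G$-invariant, $R$ acts trivially on it too.
Thus $VI_R^2\subseteq VI_KI_R=0$.

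\Part{B}{Conclusion.}
By repeated use of Part~A and then of Lemma~\ref{gain},
$$
VI_R^{\,2m^a}\subseteq VI_{R_a}^{\,m^a}
\subseteq VI_{R_{a-1}}^{\,m^{a-1}(m+1)}
\subseteq\dots\subseteq VI_R^{\,(m+1)^a}.
$$
Now $I_R$ acts nilpotently and $(m+1)^a>2m^a$.
So $VI_R^{2m^a}=0$, and $D^{2m^a}(R)$ acts trivially on $V$.
Since $\psi$ centralizes $K/R$, Lemma~\ref{few degrees}(b) gives
$D^{k'}(K)\le R$ for an $(n,r)$-bounded $k'$.
This proves $(*_t)$.
\end{proof}

\section{Locally Finite Groups}

\begin{theorem}\label{main}
Let $G$ be a locally finite group with an element $x$
such that $C_G(x)$ is a Chernikov group.
Then $G$ has a solvable subgroup of finite index.
\end{theorem}

\begin{proof}
Let $n$ be the order of $x$,
and let $H$ range over the finite subgroups of $G$ that contain $x$.
Here ``bounded'' means bounded independently of $H$.
The groups $C_H(x)$ have bounded rank, and only finitely many primes
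divide their orders.
By Corollary~\ref{height},
the solvable radical $R(H)$ has Fitting height at most some fixed $h$.
By Lemma~\ref{quotients}(b) there are a number $r$ and a finite set $\pi$,
containing the prime divisors of $n$, such that
\begin{equation}\label{centralizers}
\text{$C_{H/N}(x)$ is a $\pi$-group of rank at most $r$}
\end{equation}
for every $H$ and every solvable $N\trianglelefteq H$.

\Part{A}{The index $|H:R(H)|$ is bounded.}
Let $S_1\times\dots\times S_t$ be the socle of $H/R(H)$,
and call the simple groups $S_i$ the {\em socle factors} of $H$.
If $S_i$ lies in an $\gen x$-orbit of length $j$,
then the centralizer of $x$ in the product of that orbit
is isomorphic to $C_{S_i}(x^j)$.
This group is nontrivial by Lemma~\ref{nontrivial}.
By \eqref{centralizers} there are at most $r|\pi|$ orbits,
so $t\le t_0:=nr|\pi|$.
Moreover, Proposition~\ref{simple} applies to each $S_i$.

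By Proposition~\ref{simple}(a), all sufficiently large socle factors
are of Lie type and embed in some $\GL(d,\overline{\mathbb F}_p)$,
where $p$ is the defining characteristic and $d$ is fixed.
By \cite[Theorem~0.2]{LP}, a nonabelian simple section of a finite subgroup
of $\GL(d,\overline{\mathbb F}_p)$ has $d$-bounded order
or is of Lie type in characteristic $p$.
Outer automorphism groups of simple groups are solvable.
So the nonabelian composition factors of $H$ other than the $S_i$
have order at most $t_0!$.

It follows that for a suitable fixed $J$,
a socle factor of $H$ of order greater than $J$
is a section of a socle factor of any $H_1\ge H$,
and the two have the same defining characteristic.
Hence, as $H$ varies, at most $t_0$ characteristics occur
among the socle factors of order greater than $J$.
By Proposition~\ref{simple}(b), all socle factors have bounded order.
Since $H/R(H)$ acts faithfully on its socle, its order is bounded.

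\Part{B}{Reduction to $p$-groups.}
Choose an ultrafilter on the set of all $H$
that contains each set $\{H\mid H\ge H_0\}$.
Let $K_j$ consist of the elements that lie in $F_j(H)$ for almost all $H$.
Then $1=K_0\le K_1\le\dots\le K_h$ are normal subgroups of $G$
with locally nilpotent factors.
By Part~A, $|G:K_h|$ is finite.
So it suffices to show that each $K_{j+1}/K_j$ is solvable.

This group is the direct product of its primary components.
Let $X$ be the $p$-component.
By \eqref{centralizers} with $N=H\cap K_j$,
the finite subgroups of $C_X(x)$ are $\pi$-groups of rank at most $r$.
If $p\notin\pi$, then $p\nmid n$ and $C_X(x)=1$.
By Theorem~\ref{p-groups}(I), $X$ is then solvable,
with derived length bounded independently of $p$.
As $\pi$ is finite, it remains to prove the following.

\Part{C}{If $p\in\pi$, then $X$ is solvable.}
Let $\f$ be the $p'$-part of $x$.
By Lemma~\ref{quotients}(a),
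the finite subgroups of $C_X(\f)$ have bounded rank.
So this locally finite $p$-group is Chernikov \cite[1.G.6]{KW}.

Take $D$ as in setting (II).
Let $X_i$ be the union of the groups $D^i(Q)$,
where $Q$ runs through the finite $\f$-invariant subgroups of $X$.
This union is directed, so the $X_i$ are $\f$-invariant normal subgroups,
and each $Y=X_i/X_{i+1}$ is $p$-central.
By Theorem~\ref{p-groups}(II), $X_k=1$ for some $k$.
Thus it suffices to show that $Y$ is solvable.

By coprimeness $C_Y(\f)$ is a section of $C_X(\f)$,
so it satisfies the minimal condition on subgroups.
Hence the chain of the groups $C_Y(\f)\cap Y^{(e)}$
is constant from some $e=e_0$ on.
Again by coprimeness,
$\f$ has no nontrivial fixed point on $Y^{(e_0)}/Y^{(e)}$ for any $e\ge e_0$.
By Theorem~\ref{p-groups}(I),
the derived lengths of these quotients are bounded.
So some $Y^{(e)}$ is perfect.
But Lemma~\ref{p-central}, applied to finite subgroups,
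shows that $Y$ is hypercentral.
A perfect hypercentral group is trivial, by Gr\"un's lemma.
Therefore $Y^{(e)}=1$.
\end{proof}

\begin{example}
Let $G=\PSL(2,K)$,
where $K$ is an infinite locally finite field of odd characteristic.
Then $G$ is infinite, simple and locally finite.
As is well known,
\begin{enumerate}
\item
the centralizer of an involution has a locally cyclic subgroup of index $2$;
\item
a Klein four-subgroup is its own centralizer.
\end{enumerate}
So in Theorem~\ref{main} we can neither weaken ``Chernikov''
to ``of finite rank'',
nor replace $\gen x$ by an arbitrary finite abelian subgroup.
\end{example}

\end{document}
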